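\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\exh}{\mathrm{ex}_{\mathrm{hom}}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}

\begin{document}

\title{The Tur\'an exponents of two-dimensional complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homeomorph of a $3$-uniform hypergraph $S$ is a $3$-uniform hypergraph homeomorphic to $S$ as a simplicial complex. Linial asked how many edges on $n$ vertices force a homeomorph of $S$. We answer this question for every $S$ up to a polylogarithmic factor: discs and bouquets of discs aside, the answer is $n^{2+o(1)}$ if $S$ collapses to a graph and $n^{5/2+o(1)}$ if it does not. We also show that in the former case logarithmic factors are unavoidable, and that they may occur to arbitrarily high powers.
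\end{abstract}
\maketitle

\section{Introduction}
Extremal problems in which the forbidden object is specified only up to homeomorphism have been studied for more than fifty years. The basic question concerns graphs: how many edges force an $n$-vertex graph to contain a subdivision of a fixed graph $H$? Mader~\cite{Mader} proved that $O(n)$ edges always suffice. In higher dimensions, it is known that every fixed complex is forced by a polynomially small density whose exponent depends only on the dimension~\cite{LNY}, but the correct exponent has been found for very few complexes.

Our subject is the two-dimensional case. We call the edges of a $3$-uniform hypergraph (or \emph{$3$-graph}) its \emph{faces}, and we identify a $3$-graph with the simplicial complex generated by its faces. A \emph{homeomorph} of a $3$-graph $S$ is a $3$-graph homeomorphic to $S$, and $\exh(n,S)$ is the largest number of faces in an $n$-vertex $3$-graph containing no homeomorph of $S$. The problem of estimating $\exh(n,S)$ for a given $S$ is due to Linial; see~\cite{KLNS,LNY}.

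This problem is well understood for closed surfaces. Brown, Erd\H{o}s and S\'os~\cite{BES} showed that
\begin{equation}\label{surf}
\exh(n,S)=\Theta(n^{5/2})
\end{equation}
when $S$ is a sphere. Kupavskii, Polyanskii, Tomon and Zakharov~\cite{KPTZ} extended~\eqref{surf} to orientable surfaces, and Sankar~\cite{San1} to non-orientable ones. Surfaces with boundary may appear much earlier: Tomon~\cite{Tomon} showed that $n^{2+o(1)}$ faces force both the cylinder and the M\"obius strip; see also~\cite{Letzter}.

Much less is known about general complexes. Keevash, Long, Narayanan and Scott~\cite{KLNS} proved that $\exh(n,S)=O(n^{14/5})$ for every $S$ and conjectured that the exponent can be lowered to $5/2$, and Sankar~\cite{San2} lowered it to $8/3$. These results do not say which exponents occur, or how the exponent of $S$ depends on its topology.

Here, we shall determine the exponent of every $3$-graph. We say that $S$ is \emph{collapsible} (to a graph) if its faces can be ordered so that each face contains a pair of vertices that lies in no earlier face. A \emph{bouquet} is a homeomorph of the $3$-graph formed by $j\ge2$ faces that share one vertex and are otherwise disjoint. Our main result is the following.

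\begin{theorem}\label{main}
Let $S$ be a fixed $3$-graph with at least one face.
\begin{enumerate}
\item If $S$ is a disc, then $\exh(n,S)=0$, and if $S$ is a bouquet, then $\exh(n,S)=\Theta(n)$.
\item If $S$ is any other collapsible $3$-graph, then
\[\Omega(n^2)\le\exh(n,S)\le n^2(\log n)^{O(1)}.\]
\item If $S$ is not collapsible, then
\[\Omega(n^{5/2})\le\exh(n,S)\le O(n^{5/2}(\log n)^2).\]
\end{enumerate}
\end{theorem}

In particular, no exponent lies strictly between $2$ and $5/2$. The dividing line is not visible in homotopy: the dunce hat is contractible, yet it has the same exponent as the sphere. Theorem~\ref{main} confirms the exponent conjectured in~\cite{KLNS}, though not the conjecture itself, which asks for the bound $O(n^{5/2})$.

In view of Mader's theorem and~\eqref{surf}, one might expect all the logarithms in Theorem~\ref{main} to be artefacts of the proof. Our second result shows that they are not; the upper bound in the second part has the best possible form.

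\begin{theorem}\label{logs}
For every $j\in\N$, there exists a collapsible $3$-graph $S$ such that
\[\exh(n,S)\ge n^2(\log n)^j\]
for all sufficiently large $n$.
\end{theorem}

Our upper bounds use a pruning step that Balogh, Narayanan and Skokan~\cite{BNS} used to prove balanced supersaturation for linear cycles. They prune a hypergraph until every surviving pair has large degree, and then grow a triangulated polygon by gluing one triangle at a time to an existing side. Each step can be taken in many ways, so the polygons obtained are evenly distributed. This procedure never closes a cycle around a vertex, which is what one must do to build a general complex. We prune further, until steps that close such a cycle also have many options, and then grow discs along prescribed paths in a similarly greedy way.

Several other ingredients have precedents. Filling a $4$-cycle by means of a path in the common link of two vertices goes back to~\cite{BES}, and robust versions of this device are central to~\cite{KPTZ,San1,San2}. Our pruning lemma is a relative of a lemma of Sankar~\cite{San2}; the differences are that it produces short paths and that, after pruning, it has no exceptions. The auxiliary graphs in the proof of Theorem~\ref{t:general} resemble those used by Erd\H{o}s and Simonovits~\cite{ES} for the cube. The plan of packing copies of a $3$-graph with one very small part, which we use for Theorem~\ref{logs}, comes from Janzer's construction~\cite{Janzer} of hypergraphs without tight cycles.

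Notation and some topological facts are collected in Section~\ref{s:prelim}, and the pruning lemma is proved in Section~\ref{s:robust}. Sections~\ref{s:upper} and~\ref{s:lower} contain the upper and lower bounds respectively, the latter including Theorem~\ref{logs}. These are assembled into a proof of Theorem~\ref{main} in Section~\ref{s:proof}, and Section~\ref{s:conc} records some open problems.

\section{Preliminaries}\label{s:prelim}
Let $G$ be a $3$-graph. We write $e(G)$ for its number of faces, $N(uv)$ for the set of vertices $w$ such that $uvw$ is a face, and $\deg(uv)=|N(uv)|$ for the \emph{degree} of the pair $uv$. The \emph{shadow} $\partial G$ is the set of pairs of positive degree. The \emph{link} $L_v=L_v(G)$ is the graph formed by the pairs $xy$ for which $vxy$ is a face. Links and other auxiliary graphs are taken without isolated vertices, so $\sum_v|V(L_v)|=2|\partial G|$. If $G$ is $3$-partite, then its links are bipartite. The following facts are standard.

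\begin{proposition}\label{prune}
Every $3$-graph $G$ has a $3$-partite subgraph with at least $2e(G)/9$ faces. Also, for any $d$, we may delete at most $d|\partial G|$ faces from $G$ so that every pair in the shadow of what remains has degree greater than $d$. \qed
\end{proposition}

Homeomorphic $2$-complexes have isomorphic subdivisions (see~\cite{Brown}), so we may assume that all homeomorphisms are piecewise linear. Such maps preserve the link of each point up to homeomorphism. Call two faces equivalent if they are joined by a sequence of faces in which consecutive members share a pair of degree exactly two, and call an equivalence class a \emph{sheet}. The sheets are the closures of the components of the set of points whose link is a circle, so homeomorphisms take sheets to sheets.

A \emph{core} is a nonempty $3$-graph with no pair of degree one. By removing faces that contain a pair of degree one for as long as possible, we see that a $3$-graph is collapsible if and only if it contains no core.

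\begin{proposition}\label{core}
If $S$ is not collapsible, then there is a core $S'$ such that every homeomorph of $S$ contains a homeomorph of $S'$, and every homeomorph of $S'$ with $m$ faces has at most $m/2+2$ vertices.
\end{proposition}
\begin{proof}
Let $S'$ be a minimal core in $S$. Any core in $S$ is a union of sheets of $S$, which gives the first assertion. By minimality, $S'$ is connected, and every nonzero $2$-cycle modulo $2$ in $S'$ uses all of its faces. Hence $\chi(S')\le2$. A homeomorph of $S'$ with $m$ faces is again a core, so its shadow has at most $3m/2$ pairs, and it therefore has at most $2+3m/2-m$ vertices.
\end{proof}

We shall also need to count homeomorphs. For this, we use the theorem of Bender and Canfield~\cite{BC} that the number of rooted maps with $m$ edges on a fixed closed surface, orientable or not, is at most exponential in $m$.

\begin{proposition}\label{count}
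For every core $S$, there exists $C>0$ such that, up to isomorphism, $S$ has at most $C^m$ homeomorphs with $m$ faces for each $m\in\N$.
\end{proposition}
\begin{proof}
Let $T$ be such a homeomorph. Gluing the faces of $T$ along the pairs of degree two, and nowhere else, produces a compact surface $\Sigma$, possibly disconnected. Its boundary covers the graph $\Delta$ formed by the pairs of degree at least three. The homeomorphism type of $\Sigma$ is unchanged by subdividing $T$, so it depends only on $S$. Capping off the boundary components and applying the theorem above, we find that there are $2^{O(m)}$ possibilities for $\Sigma$ together with its cell structure.

Mark each vertex of $T$ whose link is neither a cycle nor a union of at least three internally disjoint paths with the same two ends. Then mark one vertex in each component of $\Delta$ that has no marked vertex. The number of marked vertices, and the homeomorphism types of their links, are again determined by $S$. Hence only boundedly many vertices of $\Sigma$ lie over marked vertices. They divide the boundary of $\Sigma$ into boundedly many arcs, each of which runs exactly once along one of the arcs into which the marked vertices divide $\Delta$. To recover $T$ from $\Sigma$, it suffices to list these vertices of $\Sigma$, and to say which vertices and which directed arcs are to be identified. There are $m^{O(1)}$ ways of doing so.
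\end{proof}

Finally, we record a consequence of a theorem of Erd\H{o}s and Sachs~\cite{ErSa}, obtained by passing to a bipartite double cover.

\begin{proposition}\label{girth}
For all $k,g\ge3$, there exists a $k$-regular bipartite graph of girth at least $g$ on at most $8k^g$ vertices. \qed
\end{proposition}

Throughout, logarithms are natural and $n$ is assumed to be large. Implied constants may depend on the forbidden $3$-graph.

\section{Robust connectivity}\label{s:robust}
Given $n$ and $q$, we say that distinct vertices $x$ and $y$ of a graph $\Gamma$ are \emph{$q$-linked} in $\Gamma$ if, for every set $W$ of at most $q$ vertices, $\Gamma$ contains an $x$--$y$ path of length at most $18\log n$ whose interior misses $W$. The aim of this section is to show that a little pruning makes any two vertices with a common neighbour $q$-linked.

\begin{theorem}\label{t:robust}
Let $q\in\N$ and let $\Gamma$ be a graph on at most $n$ vertices. We may delete at most $32q^2|V(\Gamma)|$ edges from $\Gamma$ to obtain a graph $\Gamma^*$ such that the ends of every path of length two in $\Gamma^*$ are $q$-linked in $\Gamma$.
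\end{theorem}
\begin{proof}
We first deal with the problem of avoiding the middle vertex of the path, using the familiar technique of growing balls~\cite{Awer}.

\begin{claim}\label{ball}
Let $H$ be a graph on at most $n$ vertices that is the union of $m$ edge-disjoint paths of length two. Suppose that for each of these paths $xzy$, there is no $x$--$y$ path of length at most $18\log n$ in $H-z$. Then $m\le2|V(H)|$.
\end{claim}
\begin{proof}
We partition $V(H)$ into clusters. Choose a vertex, let $B_i$ be the ball of radius $i$ around it, and take the least $i\ge0$ with $e(B_{i+1})\le5e(B_i)/4$. If $i\ge1$, then $(5/4)^{i-1}\le e(B_i)\le n^2/2$, so $i\le9\log n$. Declare $B_i$ to be a cluster, fix a breadth-first search tree of it rooted at its centre, delete it, and repeat in the remaining graph. At most $e(B_i)/4$ edges leave a cluster at the time of its deletion, so at most $e(H)/4=m/2$ edges join different clusters.

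Suppose that one of our paths $xzy$ lies inside a cluster and uses no tree edge. The only ancestor of a vertex that is adjacent to it is its parent, so $z$ is an ancestor of neither $x$ nor $y$. The tree then contains an $x$--$y$ path of length at most $18\log n$ avoiding $z$, which is impossible. Thus each of our paths contains a tree edge or an edge between clusters, whence $m\le|V(H)|+m/2$.
\end{proof}

Call a path of length two in $\Gamma$ \emph{bad} if its ends are not $q$-linked, and take a maximal family of edge-disjoint bad paths, say of size $M$. For each member $xzy$, fix a set $W$ of at most $q$ vertices, with $x,y\notin W$, that meets every $x$--$y$ path of length at most $18\log n$; necessarily $z\in W$.

Let $U$ contain each vertex of $\Gamma$ independently with probability $p=1/(2q)$, and say that $xzy$ \emph{survives} if $x,y\in U$ and $U\cap W=\{z\}$. This happens with probability at least $p^3(1-p)^q\ge p^3/2$. The union of the surviving paths satisfies the hypothesis of Claim~\ref{ball}, so at most $2|U|$ paths survive. Taking expectations gives $p^3M/2\le2p|V(\Gamma)|$, that is, $M\le16q^2|V(\Gamma)|$. By maximality, deleting the $2M$ edges of the family destroys every bad path.
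\end{proof}

Once $q$ has been chosen, $\Gamma^*$ will always denote one fixed subgraph of $\Gamma$ with the property in Theorem~\ref{t:robust}.

\section{Upper bounds}\label{s:upper}
We begin with collapsible $3$-graphs. For these, only the average degree of the pairs in the shadow matters.

\begin{theorem}\label{t:coll}
For every collapsible $3$-graph $S$, there exists $C>0$ such that the following holds for all large $n$. Every $3$-graph $G$ on $n$ vertices with $e(G)>(\log n)^C|\partial G|$ contains a homeomorph of $S$.
\end{theorem}
\begin{proof}
Order the faces of $S$ as $f_1,\dots,f_r$ so that each $f_i$ contains a pair $e_i$ lying in no earlier face. Let $S_0$ be the graph on $V(S)$ formed by the pairs in $\partial S\setminus\{e_1,\dots,e_r\}$, and let $S_i$ be the complex obtained from $S_{i-1}$ by adding $e_i$ and $f_i$. Note that the two pairs in $f_i$ other than $e_i$ already belong to $S_{i-1}$, and that $S_r=S$.

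Set $D_0=\lceil(\log n)^3\rceil$, $D_{i+1}=D_i^3$ and $q=D_r+2$. Let $G_0$ be a $3$-partite subgraph of $G$ with at least $2e(G)/9$ faces. We obtain $G_{i+1}$ from $G_i$ by first deleting each face $vxy$ for which $xy\notin L_v(G_i)^*$, and then pruning as in Proposition~\ref{prune} with $d=q$. Each such round removes at most $65q^2|\partial G|$ faces. Hence, if $C$ is large enough, then $G_{2r+1}$ is nonempty. By construction, the following hold for all $i\ge0$.
\begin{enumerate}
\item[(A)] Every pair in $\partial G_{i+1}$ has degree greater than $q$ in $G_{i+1}$.
\item[(B)] The ends of any path of length two in $L_v(G_{i+1})$ are $q$-linked in $L_v(G_i)$.
\end{enumerate}
Two applications of (B) allow us to reroute longer paths.

\begin{claim}\label{reroute}
Let $x$ and $y$ be distinct vertices at distance at most $D$ in $L_v(G_{i+2})$, and let $|W|\le q-2$. Then $L_v(G_i)$ contains an $x$--$y$ path whose interior misses $W$ and whose length is between $2$ and $(D+2)(9\log n)^2+2$.
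\end{claim}
\begin{proof}
Add $x$ and $y$ to $W$. By (A), $x$ and $y$ have neighbours $x'$ and $y'$ outside $W$ in $L_v(G_{i+2})$, and these are joined by a (possibly trivial) path of length at most $D+2$. Let $A$ and $B$ be the two sides of the bipartite graph $L_v(G_0)$. By (B), we may replace each segment $aba'$ of this path for which $b\in W\cap B$ by a path of length at most $18\log n$ in $L_v(G_{i+1})$ whose interior misses $W$. The resulting walk contains an $x'$--$y'$ path in $L_v(G_{i+1})$ that misses $W\cap B$. Treating the vertices of $W\cap A$ in the same way, we obtain an $x'$--$y'$ path in $L_v(G_i)$ that misses $W$. Each of the two stages multiplies the length by at most $9\log n$. It remains to add the edges $xx'$ and $y'y$.
\end{proof}

For $0\le i\le r$, we shall find a complex $T_i$ homeomorphic to $S_i$, with the edges of $S_i$ corresponding to paths, that has the following properties, where $h=2(r-i)$.
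\begin{enumerate}
\item[(i)] The faces of $T_i$ belong to $G_h$ and its edges belong to $\partial G_h$.
\item[(ii)] $T_i$ has at most $D_i$ vertices.
\item[(iii)] Any two neighbours in $T_i$ of a vertex $v$ are at distance at most $D_i$ in $L_v(G_h)$.
\end{enumerate}
Then $T_r$ will be the required homeomorph.

To construct $T_0$, take a pair $zu\in\partial G_{2r+1}$ and choose $|V(S)|$ neighbours of $u$ in $L_z(G_{2r+1})$. By (B), these are pairwise $q$-linked in $L_z(G_{2r})$. We may therefore greedily join them up to form a subdivision $T_0$ of $S_0$ in $L_z(G_{2r})$ with $O(\log n)$ vertices. Property (iii) holds because every neighbour of $v$ in $T_0$ is adjacent to $z$ in $L_v(G_{2r})$.

Now suppose that $T_i$ has been constructed for some $i<r$. The two pairs in $f_{i+1}$ other than $e_{i+1}$ correspond to a path $P=v_0v_1\dots v_\ell$ in $T_i$. Using (A), choose distinct new vertices $w_1,\dots,w_\ell$ such that each $v_{j-1}v_jw_j$ is a face of $G_h$. For $1\le j<\ell$, property (iii) shows that $w_j$ and $w_{j+1}$ are at distance at most $D_i+2$ in $L_{v_j}(G_h)$. Applying Claim~\ref{reroute} for each $j$ in turn, we join them by a path $Q_j$ in $L_{v_j}(G_{h-2})$ of length at most $100D_i(\log n)^2$ whose interior consists of vertices not yet used. This is possible because the total number of vertices used is $O(D_i^2(\log n)^2)$, which is at most $D_{i+1}\le q-2$.

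The faces $v_{j-1}v_jw_j$, together with the cones from $v_j$ over $Q_j$, form a disc. Its boundary consists of $P$ and the path
\[P'=v_0\,w_1\,Q_1\,w_2\,Q_2\cdots Q_{\ell-1}\,w_\ell\,v_\ell.\]
Every edge of the disc outside $P$ contains a new vertex, so the disc meets $T_i$ precisely in $P$. Adding it to $T_i$ therefore gives a complex $T_{i+1}$ homeomorphic to $S_{i+1}$, in which $e_{i+1}$ corresponds to $P'$.

We have already checked (i) and (ii). For (iii), note that the link of a new vertex in the disc is a path of length at most three. If $v$ is an old vertex, then each of its new neighbours is within distance $100D_i(\log n)^2+1$ of one of its old neighbours in $L_v(G_{h-2})$. This completes the induction.
\end{proof}

The last face of a core must be attached along its entire boundary, so the argument above cannot produce one. The next theorem shows that any complex can be built once pairs have degree a little larger than $\sqrt n$.

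\begin{theorem}\label{t:general}
For every $3$-graph $S$, we have $\exh(n,S)=O(n^{5/2}(\log n)^2)$.
\end{theorem}
\begin{proof}
Suppose that $V(S)=\{1,\dots,t\}$. Let $K$ be a large constant depending on $t$; implied constants in this proof will not depend on $K$. Set $q=\lceil K(\log n)^2\rceil$ and $d=Kq\sqrt n$. By Proposition~\ref{prune}, any $n$-vertex $3$-graph with at least $5dn^2$ faces has a nonempty $3$-partite subgraph $G$ in which every pair in $\partial G$ has degree at least $d$. We shall find a homeomorph of $S$ in $G$. Let $X$, $Y$ and $Z$ be the parts of $G$, let $m=e(G)$, and note that $|\partial G|\le3m/d$.

For distinct vertices $u$ and $v$ in the same part, write $L_{uv}=L_u\cap L_v$. For $z\in Z$, call a path $uwv$ in $L_z$ \emph{good} if $wz\in L_{uv}^*$. If $uwv$ and $uw'v$ are distinct good paths in $L_z$, then $w$ and $w'$ are $q$-linked in $L_{uv}$. Any $w$--$w'$ path in $L_{uv}$ has even length, and the cones over it from $u$ and $v$ form a disc bounded by the cycle $uwvw'$. This cycle is therefore \emph{fillable}: for any set $W$ of at most $q$ vertices, it bounds a disc in $G$ with at most $18\log n$ interior vertices, none of them in $W$, in which every edge not on the boundary contains an interior vertex.

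Next, for $z\in Z$, $a\in X$ and $c\in Y$, let $\Gamma(z,a,c)$ be the graph of all pairs $yx$ such that $ayxc$ is a path in $L_z$ and both $ayx$ and $yxc$ are good. Call $(z,a,y,x,c)$ \emph{sound} if $yx\in\Gamma(z,a,c)^*$.

After exchanging $X$ and $Y$ if necessary, the set $E$ of faces $xyz$ with $\deg(yz)\le\deg(xz)$ has size at least $m/2$. Define a random tuple $(z,a,y,x,c)$ by choosing $xyz\in E$ uniformly, and then choosing $a\in N(yz)$ and $c\in N(xz)$ uniformly and independently. Each value of this tuple has probability at most $2/(md^2)$, and each value of $(z,a,y,x)$ or of $(z,y,x,c)$ has probability at most $2/(md)$.

\begin{claim}\label{sound}
The random tuple is sound with probability $1-O(K^{-2})$.
\end{claim}
\begin{proof}
The probability that $a=x$ or $c=y$ is at most $2/d$. By Theorem~\ref{t:robust}, the number of tuples $(z,u,w,v)$ for which $uwv$ is a path in $L_z$ that is not good is at most
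\[32q^2\sum_{u,v}|V(L_{uv})|\le64q^2n|\partial G|=O(q^2nm/d).\]
Similarly, the number of tuples for which $yx$ belongs to $\Gamma(z,a,c)$ but not to $\Gamma(z,a,c)^*$ is at most
\[32q^2\sum_{z,a,c}\bigl(\deg(az)+\deg(cz)\bigr)=O(q^2nm).\]
The probability of failure is thus at most $2/d+O(q^2n/d^2)=O(K^{-2})$.
\end{proof}

We now choose the vertices of a frame for our homeomorph.

\begin{claim}\label{frame}
There exist $z\in Z$, $y\in Y$ and distinct vertices $x_i$, $c_{ij}$ and $a_f$, indexed by $i\in V(S)$, $ij\in\partial S$ and the faces $f$ of $S$, such that $(z,a_f,y,x_i,c_{ij})$ is sound whenever $i\in\{i,j\}\subset f$.
\end{claim}
\begin{proof}
Sample $(z,y,c)$ as above. Write $\pi(\cdot\mid z,y,c)$ for the conditional law of $x$ given these three vertices, and sample $x_1,\dots,x_t$ independently from it. Then, independently for each $ij\in\partial S$, sample $c_{ij}$ from the conditional law of $c$ given $(z,y,x_i,x_j)$. Finally, choose each $a_f$ uniformly and independently from $N(yz)$.

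Since $(z,y,x_i,x_j,c_{ij})$ has the same law as $(z,y,x_i,x_j,c)$, each tuple in the statement has the law considered in Claim~\ref{sound}. All of them are therefore sound with probability at least $1/2$, provided $K$ is large. It remains to show that any two of the vertices coincide with probability $o(1)$.

For a coincidence involving some $a_f$, this probability is at most $1/d$. Next, there are at most $3nm/d$ possible values of $(z,y,c)$, so
\begin{equation}\label{xx}
\mathbb{E}\,\pi(x_2\mid z,y,c)=\P(x_1=x_2)\le\sum_{z,y,c}\max_x\P(z,y,x,c)\le\frac{6n}{d^2}.
\end{equation}
Lastly, by conditional independence, the probability that $c_{ij}$ equals some specified other $c_{kl}$ is at most
\[\sum_{z,y,x_1,x_2}\max_c\P(z,y,x_1,x_2,c),\]
where, for each outcome of positive probability,
\[\P(z,y,x_1,x_2,c)=\frac{\pi(x_2\mid z,y,c)}{|E|\deg(x_1z)}.\]
Let $\theta=\sqrt n/d$. By~\eqref{xx} and Markov's inequality, the terms in which the maximising $c$ has $\pi(x_2\mid z,y,c)>\theta$ contribute at most $6\theta$. For each $x_1yz\in E$, there are $\deg(yz)\le\deg(x_1z)$ choices for $x_2$, so the other terms contribute at most $\theta$. As $\theta=o(1)$, the claim follows.
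\end{proof}

For each face $f$ and each pair $ij\subset f$, the path $x_iyx_j$ lies in $\Gamma(z,a_f,c_{ij})^*$, so $x_i$ and $x_j$ are $q$-linked in $\Gamma(z,a_f,c_{ij})$. We may thus greedily choose $x_i$--$x_j$ paths $P_{f,ij}$ in these graphs, each of even length at most $18\log n$, whose interiors are disjoint from each other and from all the vertices named in Claim~\ref{frame}.

Fix a face $f=ijk$. Its three paths form a cycle $C_f$ that alternates between $X$ and $Y$. Join $a_f$ to each vertex of $C_f$ in $Y$; this divides a disc bounded by $C_f$ into quadrilaterals of the form $a_fy'x'y''$. On the other side of $P_{f,ij}$, join $c_{ij}$ to each vertex of that path in $X$, creating quadrilaterals of the form $c_{ij}x'y'x''$, and do the same for the other two paths. Together, these quadrilaterals form a disc with boundary
\[x_i\,c_{ij}\,x_j\,c_{jk}\,x_k\,c_{ik}.\]
The discs belonging to different faces meet only on their boundaries, and their union is homeomorphic to $S$.

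By the definition of the graphs $\Gamma(z,a,c)$, each quadrilateral is the union of two good paths in $L_z$ with the same ends. These are $a_fy'x'$ and $a_fy''x'$ for the first kind, and $y'x'c_{ij}$ and $y'x''c_{ij}$ for the second. Hence every quadrilateral is fillable. There are $O(\log n)$ quadrilaterals, each needing $O(\log n)$ interior vertices, so if $K$ is large, then we may fill them one after another using only new vertices. This produces a homeomorph of $S$ in $G$.
\end{proof}

\section{Lower bounds}\label{s:lower}
Our first construction is by random deletion. Its analysis follows the pattern of the known arguments for surfaces and for random complexes~\cite{KPTZ,GW}.

\begin{theorem}\label{t:lower}
If $S$ is not collapsible, then $\exh(n,S)=\Omega(n^{5/2})$.
\end{theorem}
\begin{proof}
Let $S'$ be the core given by Proposition~\ref{core}, and let $C\ge1$ be the constant given for $S'$ by Proposition~\ref{count}. Form a $3$-graph on $n$ vertices by including each triple independently with probability $p=1/(2C\sqrt n)$. The expected number of homeomorphs of $S'$ that it contains is at most
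\[\sum_{m\ge1}C^mn^{m/2+2}p^m=n^2.\]
Deleting a face from each of them leaves $\Omega(n^{5/2})$ faces in expectation, and what remains contains no homeomorph of $S$.
\end{proof}

We turn to Theorem~\ref{logs}. The idea is to make every disc in the host $3$-graph grow rapidly from one layer to the next, and at the same time to make one of its three parts too small to accommodate this growth.

\begin{proof}[Proof of Theorem~\ref{logs}]
Let $h=2j+1$. Take a disc $P$ with $2h+1$ disjoint concentric circles in its interior, and attach an annulus to each of these circles along one of its two boundary components. Let $S$ be a triangulation of the resulting space. A core in $S$ would be a union of sheets. It could contain none of the attached annuli, and hence, working inwards from the boundary of $P$, no sheet in $P$ either. Thus $S$ is collapsible.

In any homeomorph of $S$, the circles correspond to cycles of pairs of degree three, and $P$ corresponds to a union of sheets. So any homeomorph of $S$ contains a \emph{deep disc}, by which we mean a triangulated disc with $2h+1$ disjoint nested cycles in its interior. It suffices to construct a dense $3$-graph with no deep disc.

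Let $g=\lfloor\log n/(2h\log\log n)\rfloor$, and choose a prime $s=\Theta(g^{h/2})$ for which
\begin{equation}\label{kbound}
k=s^2+s+1<\left(\frac{g-6}{6}\right)^h.
\end{equation}
Since $k\le(\log n)^h$, we have $k^g\le\sqrt n$. By Proposition~\ref{girth}, there is a $k$-regular bipartite graph $\Gamma$ of girth at least $g$ on $O(\sqrt n)$ vertices; let its parts be $X$ and $Y$. Let $Z$ be the set of $k$ points of a projective plane of order $s$. By K\H{o}nig's theorem, we may properly colour the edges of $\Gamma$ with the $k$ lines of this plane. Let $F$ be the $3$-graph whose faces are the triples $xyz$ such that $xy\in\Gamma$ and $z$ lies on the line colouring $xy$. Then
\[e(F)=(s+1)e(\Gamma)\quad\text{and}\quad|\partial F|=3e(\Gamma).\]
The link of a vertex in $X\cup Y$ is the incidence graph of the plane, which has girth six. The link of a vertex in $Z$ is a subgraph of $\Gamma$, and so has girth at least $g$.

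\begin{claim}\label{nodeep}
The $3$-graph $F$ contains no deep disc.
\end{claim}
\begin{proof}
Suppose otherwise, and let $D_1\subset D_2\subset\dots\subset D_{2h+1}$ be the discs bounded by the nested cycles. Every vertex of $D_i$ is an interior vertex of $D_{i+1}$. Write $z_i$ for the number of vertices of $D_i$ in $Z$, and note that $z_1\ge1$.

Writing $\delta(v)$ for the number of neighbours of $v$ in $D_{i+1}$, Euler's formula gives
\[\sum_{v\text{ interior}}(\delta(v)-6)=\sum_{v\text{ on the boundary}}(4-\delta(v))-6\le2|V(D_{i+1})|.\]
The neighbours of an interior vertex form a cycle in its link. Hence each term on the left is non-negative, and each vertex of $D_i$ in $Z$ contributes at least $g-6$. It follows that $(g-6)z_i\le2|V(D_{i+1})|$.

Next, suppose that $D_{i+1}$ has $u$ vertices in $X\cup Y$. Each of them is interior to $D_{i+2}$, and so has at least three neighbours in $Z$ within $D_{i+2}$. These adjacencies form a planar bipartite graph, so $3u\le2(u+z_{i+2})$. Thus $|V(D_{i+1})|\le3z_{i+2}$.

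Combining the two estimates gives $z_{i+2}\ge(g-6)z_i/6$. By~\eqref{kbound}, this implies that $z_{2h+1}>k=|Z|$, a contradiction.
\end{proof}

Now place $M=\lfloor\binom n2/(18e(\Gamma))\rfloor$ copies of $F$ independently and uniformly at random on a set of $n$ vertices. Retain a face of one copy only if none of its three pairs lies in the shadow of another copy. A given face is discarded with probability at most $3M|\partial F|/\binom n2\le1/2$, so for some outcome we retain at least
\[Me(F)/2=\Omega(n^2s)=\Omega\left(n^2\left(\frac{\log n}{\log\log n}\right)^{j+1/2}\right)\]
faces. Two retained faces that share a pair come from the same copy, so any disc formed by retained faces lies in a single copy. By Claim~\ref{nodeep}, the retained faces contain no homeomorph of $S$.
\end{proof}

\section{Proof of the main result}\label{s:proof}
All that remains is to deal with the complexes whose Tur\'an numbers are subquadratic.

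\begin{proof}[Proof of Theorem~\ref{main}]
The third part follows from Theorems~\ref{t:general} and~\ref{t:lower}, and the upper bound in the second part follows from Theorem~\ref{t:coll}.

For the lower bound in the second part, consider two $3$-graphs with $\Omega(n^2)$ faces: the \emph{star} of all triples containing a fixed vertex, and the $3$-graph of all triples with sum zero modulo $n$. Suppose that both contain a homeomorph of $S$. Using the star, we see that $S$ is homeomorphic to the cone over some graph $H$. No two faces of the second $3$-graph share a pair, so in any of its subgraphs, the link of each point is a circle or a disjoint union of arcs. Hence $H$ is a cycle or a disjoint union of paths, and $S$ is a disc or a bouquet.

We are left with the first part. A single face is a homeomorph of a disc, so let $S$ be a bouquet of $j\ge2$ discs. A collection of $\lfloor n/3\rfloor$ disjoint faces contains no homeomorph of $S$. Conversely, if $G$ contains no homeomorph of $S$, then no link in $G$ contains a matching of size $j$. Call a pair \emph{heavy} if its degree is at least $2j$. Each vertex lies in fewer than $j$ heavy pairs, since otherwise we could find such a matching greedily. Each link has a vertex cover of size less than $2j$, so each vertex $v$ lies in at most $4j^2$ faces in which neither pair containing $v$ is heavy. Any face not counted in this way contains two heavy pairs, and there are at most $j^2n$ such faces. Thus $e(G)\le5j^2n$.
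\end{proof}

\section{Conclusion}\label{s:conc}
Two questions about logarithmic factors remain. First, which collapsible $3$-graphs $S$ satisfy $\exh(n,S)=O(n^2)$? Cones over graphs do, by Mader's theorem applied in a link, while the complexes in Theorem~\ref{logs} do not; we have not decided the case of the M\"obius strip. Second, we have not been able to remove the logarithmic factor from Theorem~\ref{t:general}, as conjectured in~\cite{KLNS}. It arises because we must keep the fillings of an unbounded number of quadrilaterals disjoint. Theorem~\ref{logs} shows that a shortage of vertices of this kind is a real obstruction at density $n^2$, but we know of no comparable construction at density $n^{5/2}$.

\begin{thebibliography}{99}
\bibitem{Awer} B.~Awerbuch, \emph{Complexity of network synchronization}, J. ACM \textbf{32} (1985), 804--823.
\bibitem{BNS} J.~Balogh, B.~Narayanan and J.~Skokan, \emph{The number of hypergraphs without linear cycles}, J. Combin. Theory Ser. B \textbf{134} (2019), 309--321.
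\bibitem{BC} E.~A.~Bender and E.~R.~Canfield, \emph{The asymptotic number of rooted maps on a surface}, J. Combin. Theory Ser. A \textbf{43} (1986), 244--257.
\bibitem{Brown} E.~M.~Brown, \emph{The Hauptvermutung for $3$-complexes}, Trans. Amer. Math. Soc. \textbf{144} (1969), 173--196.
\bibitem{BES} W.~G.~Brown, P.~Erd\H{o}s and V.~T.~S\'os, \emph{On the existence of triangulated spheres in $3$-graphs, and related problems}, Period. Math. Hungar. \textbf{3} (1973), 221--228.
\bibitem{ErSa} P.~Erd\H{o}s and H.~Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe \textbf{12} (1963), 251--257.
\bibitem{ES} P.~Erd\H{o}s and M.~Simonovits, \emph{Some extremal problems in graph theory}, Combinatorial theory and its applications, I, North-Holland, 1970, 377--390.
\bibitem{GW} A.~Gundert and U.~Wagner, \emph{On topological minors in random simplicial complexes}, Proc. Amer. Math. Soc. \textbf{144} (2016), 1815--1828.
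\bibitem{Janzer} B.~Janzer, \emph{Large hypergraphs without tight cycles}, Comb. Theory \textbf{1} (2021).
\bibitem{KLNS} P.~Keevash, J.~Long, B.~Narayanan and A.~Scott, \emph{A universal exponent for homeomorphs}, Israel J. Math. \textbf{243} (2021), 141--154.
\bibitem{KPTZ} A.~Kupavskii, A.~Polyanskii, I.~Tomon and D.~Zakharov, \emph{The extremal number of surfaces}, Int. Math. Res. Not. (2022), 13246--13271.
\bibitem{Letzter} S.~Letzter, \emph{Hypergraphs with no tight cycles}, Proc. Amer. Math. Soc. \textbf{151} (2023), 455--462.
\bibitem{LNY} J.~Long, B.~Narayanan and C.~Yap, \emph{Simplicial homeomorphs and trace-bounded hypergraphs}, Discrete Anal. 2022:6.
\bibitem{Mader} W.~Mader, \emph{Homomorphieeigenschaften und mittlere Kantendichte von Graphen}, Math. Ann. \textbf{174} (1967), 265--268.
\bibitem{San1} M.~Sankar, \emph{The Tur\'an number of surfaces}, arXiv:2210.11041.
\bibitem{San2} M.~Sankar, \emph{An improved Tur\'an exponent for $2$-complexes}, arXiv:2408.09029.
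\bibitem{Tomon} I.~Tomon, \emph{Robust (rainbow) subdivisions and simplicial cycles}, Adv. Comb. 2024:1.
\end{thebibliography}

\end{document}
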